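\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Complete properly embedded minimal surfaces\\ in convex bodies of $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every convex domain of $\R^3$ contains a complete minimal surface that is properly \emph{embedded} in it. In particular, there are complete embedded minimal surfaces inside a ball. The surfaces have infinite genus and one end. On a compact convex subset of the domain they approximate any embedded minimal surface whose boundary avoids that subset. The proof rests on a method for removing all self-intersections, triple points included, from a compact minimal surface with boundary.
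\end{abstract}

\section{Introduction}

The Calabi--Yau problem asks whether a complete minimal surface can be confined to a small region of $\R^3$. For immersions it can. Jorge and Xavier \cite{JX} found an example in a slab, and Nadirashvili \cite{Na} found one in a ball. Mart\'in and Morales \cite{MM} proved that every convex domain contains a complete, properly immersed minimal disk, together with an approximation theorem. Their work was extended to arbitrary topology by Ferrer, Mart\'in and Meeks \cite{FMM}, and to prescribed bordered Riemann surfaces in minimally convex domains by Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c and L\'opez \cite{ADFL}. None of these constructions gives an embedded surface.

For embeddings the known results are obstructions. A complete connected embedded minimal surface is proper in $\R^3$, and hence unbounded, if it has finite topology (Colding and Minicozzi \cite{CM}), positive injectivity radius (Meeks and Rosenberg \cite{MR}), or finite genus and countably many ends (Meeks, P\'erez and Ros \cite{MPR}). The Embedded Calabi--Yau Conjecture of Mart\'in, Meeks, Nadirashvili, P\'erez and Ros \cite[Conjecture 1]{FMM} predicts that bounded examples do exist when all ends have infinite genus. To our knowledge, not even a nonproper complete connected embedded minimal surface has been constructed in $\R^3$. In higher dimensions, nonproper hypersurfaces were recently obtained by Aryan and McWeeney \cite{AM}.

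We show that the theorems of \cite{MM} hold for embeddings, once disks are replaced by surfaces of infinite genus.

\begin{thmA}
Every convex domain $D\subset\R^3$, bounded or not and smooth or not, contains a complete connected minimal surface that is properly embedded in $D$. The surface has infinite genus and one end.
\end{thmA}

\begin{thmB}
Let $K$ be a compact convex subset of a convex domain $D$, and let $\Sigma$ be a compact embedded minimal surface with $\partial\Sigma\cap K=\emptyset$. Then there are surfaces as in Theorem A that converge to $\Sigma$, smoothly and with multiplicity one, in a neighborhood of $K$.
\end{thmB}

By \cite{CM}, a bounded one-ended example must have infinite genus. Theorem A establishes the predicted existence for the orientable one-ended surface in convex domains. It is not the whole conjecture of \cite{FMM}: we do not treat other topological types or nonconvex domains, and we do not address the necessity of infinite genus in general.

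Completeness is obtained by making the surface miss a labyrinth of convex obstacles, as Globevnik \cite{Gl} and Alarc\'on, Globevnik and L\'opez \cite{AGL} did for complex hypersurfaces. To miss one obstacle, we cut the surface by a plane and continue it inside a thin slab until it leaves a large ball (Lemma \ref{l:stop}). The continuation is only immersed, and most of the paper is devoted to removing its self-intersections.

Desingularization was used for complex curves in $\mathbb C^2$ by Alarc\'on and L\'opez \cite{AL2}. For minimal surfaces the strategy is discussed by Kapouleas \cite{Ka2}, who points out that triple points stand in its way. We deal with double curves and triple points separately.

Double curves are replaced by Scherk towers (Lemma \ref{l:double}), in the tradition of Traizet \cite{Tr} and Kapouleas \cite{Ka1}. A general theorem of this kind is announced and outlined in \cite{Ka2}. We do not rely on it, and we prove the version that we need. The proof combines an expansion to arbitrary order, based on Whitham's averaging \cite{Wh}, with an eigenvalue count in the manner of Montiel and Ros \cite{MoR}.

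Triple points are replaced by the minimal projective plane with three flat ends of Kusner and Bryant \cite{Ku,Br}. This surface fits only one configuration of three planes. We therefore first turn the sheets by inserting small catenoidal necks, each leading to an auxiliary embedded surface. The auxiliary surfaces create new triple points, but these can be removed by applying Lemma \ref{l:double} to one layer at a time (Lemmas \ref{l:insert} and \ref{l:embed}).

The theorems are proved in Section \ref{s:main}, where we also draw a consequence for the type problem.

\section{Preliminaries and Notation}

\subsection{Minimal surface background}

Unless it is said to be complete, a \emph{surface} is a compact surface $S$ with an immersion $X:S\to\R^3$. It need not be connected or orientable, and each component has nonempty boundary. A \emph{double} (\emph{triple}) point is a point with at least two (three) preimages. We say that $S$ \emph{lies over} a compact set $C$ if $X(\partial S)\cap C=\emptyset$. We freely discard pieces outside a neighborhood of $C$, so our minimal surfaces extend beyond their boundaries. Convergence \emph{in an open set} means smooth convergence with multiplicity one on its compact subsets.

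Sections of the normal bundle are written as functions by means of a local unit normal $\nu$. The first variation of area is $-\int Hu$, the Jacobi operator is $L=\Delta+|A|^2+\mathrm{Ric}(\nu,\nu)$, and $Q$ is the quadratic form of $-L$. A surface is \emph{nondegenerate} if $0$ is not a Dirichlet eigenvalue of $L$. By strict monotonicity of eigenvalues, this can be arranged by moving the boundary slightly. A surface is in \emph{general position} if the normals of the sheets through any point are linearly independent and no triple point has a preimage on $\partial S$.

\begin{claim}\label{c:flex}
Let $S$ be a minimal surface in $\R^3$.
\begin{enumerate}[\rm(i)]
\item Without boundary conditions, $L:C^{2,\alpha}(S)\to C^{0,\alpha}(S)$ is onto.
\item Jacobi fields take arbitrary $1$-jets at any finite set of points.
\item $S$ is a smooth limit of minimal surfaces in general position.
\end{enumerate}
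\end{claim}

\begin{proof}
Extend $S$ to a slightly larger nondegenerate surface $S'$. Solving on $S'$ gives (i).

Let $\mu$ be a distribution of order at most one, supported on a finite set, that annihilates all Jacobi fields of $S$. Solve $Lw=\mu$ on $S'$ with zero boundary values. Pairing with solutions of $Lu=f$, where $f$ is supported in $S'\setminus S$, shows that $w=0$ on $S'\setminus S$. By unique continuation $w$ is supported on the finite set. Then $Lw$ has order at least two unless $w=0$. This proves (ii).

By (i) and the implicit function theorem, every finite-dimensional space of Jacobi fields is tangent to a family of minimal graphs over $S$. Immersions near $X$ are injective on intrinsic balls of a fixed radius $\delta$. By (ii) and compactness, one such space takes arbitrary values at all quadruples of $\delta$-separated points. Parametric transversality gives (iii).
\end{proof}

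We shall use the Mergelyan theorem for minimal surfaces (\cite{AL1}, \cite[Theorem 3.6.1]{AFL}) in the following form. Let $M$ be a compact domain in an open Riemann surface, with finitely many disjoint arcs attached transversally at their endpoints. Let a conformal minimal immersion of $M$ be continued along the arcs by regular curves, with its oriented tangent planes continued as planes tangent to these curves. Then the resulting map is a $C^1$ limit of nonflat conformal minimal immersions of neighborhoods of the union.

\subsubsection{Scherk towers}

For $0<\theta<\pi/2$, let $\T_\theta\subset\R^2\times(\R/2\pi\Z)$ be the embedded minimal surface
\[
\cos^2\theta\,\cosh\frac{y_1}{\cos\theta}-\sin^2\theta\,\cosh\frac{y_2}{\sin\theta}=\cos\tau .
\]
It is invariant under $y\mapsto -y$ and under reflection in the planes $\tau\in\pi\Z$. It has four ends, in the directions $(\pm\cos\theta,\pm\sin\theta)$, numbered cyclically. Let $r\ge0$ be a symmetric function that equals the linear coordinate along each end. Let $\eta$ be a cutoff that is $0$ on the core and $1$ far out on the ends. A function \emph{decays} if it and all its derivatives are $O(e^{-cr})$ for every $c<1$. Each end is the graph of a constant plus a decaying function.

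The Gauss map $\nu=(\nu_1,\nu_2,\nu_3)$ is a conformal diffeomorphism onto the sphere minus four equatorial points $\nu(\infty_j)$, with $\nu(\infty_{j+2})=-\nu(\infty_j)$. It maps each half-period $j\pi<\tau<(j+1)\pi$ onto a hemisphere. The function $\nu_3$ decays, and it vanishes to first order exactly on $\tau\in\pi\Z$. Let $\J$ be the Jacobi operator of $\T_\theta$. We need three facts.

\begin{enumerate}[(S1)]
\item \emph{If $f$ decays and $\int f\nu_i=0$ for $i=1,2,3$, then $\J w=f$ has a solution that is a constant plus a decaying function on each end.} Under the Gauss map the equation becomes $(\Delta+2)w=\tilde f$ on the sphere, with $\tilde f\in L^p$ for some $p>1$. The solution orthogonal to the $\nu_i$ is bounded and depends smoothly on parameters. Fourier series on the ends give its asymptotics.

\item \emph{Let $h$ be the variation of the mean curvature of $\T_\theta$ under a constant variation of the flat metric. Then $h$ decays and $\int h\nu_i=0$ for all $i$.} In any constant metric the asymptotic planes are minimal and the conormals of opposite ends cancel. So $\int H\nu=0$ by the first variation formula for translations, and we differentiate this identity.

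\item \emph{Let $\alpha r$ denote the function equal to $\alpha_jr$ on the $j$-th end. Then $\int\J(\eta\alpha r)\,\nu=2\pi\sum_j\alpha_j\nu(\infty_j)$.} This is Green's formula. The sum vanishes if $\alpha_{j+2}=\alpha_j$. It takes each horizontal value exactly once among the $\alpha$ with $\alpha_{j+2}=-\alpha_j$.
\end{enumerate}

\subsubsection{Kusner's surface}

The Weierstrass data
\[
G=\frac{z^2(z^3-\sqrt5)}{\sqrt5z^3+1},\qquad \omega=\frac{i(\sqrt5z^3+1)^2}{(z^6+\sqrt5z^3-1)^2}\,dz
\]
define the orientable double cover of a complete minimal immersion of the projective plane with three embedded flat ends \cite{Ku,Br}. We call it \emph{Kusner's surface}. At the three roots of $z^3=(3-\sqrt5)/2$ one has $G=-z^2$, so the normals of the three ends are linearly independent. The Gauss map $G$ has degree five. Its eight branch points are the six punctures, $0$ and $\infty$.

\begin{claim}\label{c:kusner}
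Kusner's surface has no triple points. On a plane, a catenoid or Kusner's surface, every Jacobi field that is $O(|x|^{-3/2})$ vanishes.
\end{claim}

\begin{proof}
The area density at infinity is three. By the monotonicity formula, a triple point would force the surface to be a cone.

The second assertion is clear for a plane. In the other cases, lift the field $u$ to the punctured sphere. It solves $\Delta u+2u=0$ for the metric $\lambda|dz|^2$ pulled back by the Gauss map. It extends smoothly to the punctures, where $u=0$ and $du=0$. As in \cite{MoR}, the quadratic differential $(u_{zz}-(\log\lambda)_zu_z)\,dz^2$ is meromorphic. Its poles are simple and can occur only at branch points where $du\ne0$. So it has at most two simple poles on the sphere, and it must vanish. Hence $u=\langle e,\nu\rangle$ for a constant vector $e$. For the catenoid, the vanishing of the $1$-jet at a puncture gives $e=0$. For Kusner's surface, $e$ is orthogonal to three independent normals.
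\end{proof}

\subsection{Background on convex geometry}

A \emph{convex body} is a compact convex set with nonempty interior. The next claim is a variant of the labyrinth in \cite{AGL}.

\begin{claim}\label{c:lab}
Let $K\subset\Int K'$ be convex bodies. There are compact convex sets $T_1,\dots,T_l\subset\Int K'$ such that each $T_j$ is disjoint from the convex hull of $K\cup T_1\cup\dots\cup T_{j-1}$, and every path from $K$ to $\partial K'$ that misses them all has length greater than $1$.
\end{claim}

\begin{proof}
Choose a smooth, positively curved convex body $E\supset K$ whose parallel bodies $E_t$, $0\le t\le d$, lie in $\Int K'$. Let $\sigma_t$ be the support function of $E_t$, and let $x_t(e)\in\partial E_t$ be the point with outer normal $e$. There are constants $c_1,c_2>0$ with
\[
c_1|e-e'|^2\le\sigma_t(e)-\langle x_t(e'),e\rangle\le c_2|e-e'|^2 .
\]
For small $\rho$ put $h=8c_2\rho^2$, and consider the caps $T(t,e)=\{x\in E_t:\langle x,e\rangle\ge\sigma_t(e)-h/2\}$. Such a cap misses $E_{t-h}$, and it contains $x_t(e')$ whenever $|e-e'|\le2\rho$. Two caps with the same $t$ are disjoint if their directions are more than $4\rho\sqrt{c_2/c_1}$ apart.

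Split a maximal $\rho$-separated subset of the sphere into $m$ classes, each with this larger separation. The number $m$ can be taken independent of $\rho$. At the level $t=jh\le d$, $j\ge1$, take the caps whose directions lie in the class $j$ modulo $m$. List all caps by increasing level. Then the first assertion holds.

The outer normal of the parallel surface through $x$ is a Lipschitz function of $x$. So a path that crosses $m$ consecutive levels with length less than $c\rho$ has all these normals within $2\rho$ of one chosen direction, and it meets a cap. A path that misses the caps therefore has length at least $c\rho\lfloor d/(mh)\rfloor$, which tends to infinity as $\rho\to0$.
\end{proof}

\section{Preliminary Lemmas}

The first two lemmas are gluing constructions. Lemma \ref{l:embed} combines them and is used to prove Lemma \ref{l:stop}.

\begin{lemma}\label{l:double}
Let $S$ be a nondegenerate minimal surface for a Riemannian metric $g$ on $\R^3$. Suppose that two interior sheets cross transversally along a simple closed curve $\gamma$, and let $\tilde\gamma\subset S$ be the corresponding double cover of $\gamma$. Other sheets are allowed to meet $\gamma$. Then there are minimal surfaces $S_k$, obtained by surgery near $\tilde\gamma$, such that:
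\begin{enumerate}[\rm({a}.1)]
\item $S_k\to S$ smoothly away from $\tilde\gamma$;
\item in a fixed tube about $\gamma$, the part of $S_k$ replacing the two sheets is embedded and converges to their union in Hausdorff distance;
\item near each point of $\gamma$ this part is a small, slightly deformed Scherk tower, whose ends continue as graphs over the four half-sheets.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:insert}
Let $S$ be a minimal surface in $\R^3$. Let $q_1,\dots,q_k$ be distinct interior points mapped to the origin, with tangent planes $\Pi_1,\dots,\Pi_k$. Let $M$ be an abstract disjoint union of planes, catenoids and Kusner surfaces with $k$ ends in all, the $i$-th parallel to $\Pi_i$. Mark at most one point on each component of $M$. For small $\eps$ there are minimal surfaces $S_\eps$, obtained by removing a disk about each $q_i$ and attaching the $i$-th end of $M$ there, such that:
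\begin{enumerate}[\rm({b}.1)]
\item $S_\eps\to S$ smoothly away from the $q_i$;
\item the inserted part, scaled by $\eps^{-1}$, converges to $M$ smoothly on compact sets, and at the marked points it has exactly the position and tangent plane of $M$;
\item given $\delta>0$, there are $R$ and $r_0$ such that, for small $\eps$, the $i$-th connecting annulus is the graph over $\{x\in\Pi_i:R\eps\le|x|\le r_0\}$ of a function $h$ with $|h|/|x|+|\nabla h|\le\delta$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{l:embed}
Let $C$ be a convex body and $\Lambda=\{a<x_3<b\}$. Let $S$ be a minimal surface over $C$ whose double points all lie in $\Lambda$. Then there are embedded minimal surfaces over $C$ that converge to $S$ in $\Int C\setminus\overline\Lambda$.
\end{lemma}

\begin{lemma}\label{l:stop}
Let $C$ be a convex body, let $a<b$, and let $\Sigma$ be an embedded minimal surface over $C\cap\{x_3\le b\}$. Then there are embedded minimal surfaces over $C$ that converge to $\Sigma$ in $\Int C\cap\{x_3<a\}$ and eventually miss each compact subset of $\Int C\cap\{x_3>b\}$.
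\end{lemma}

\subsection{Proof of Lemma \ref{l:double}}

We construct a circle of surfaces $S_\varphi$ that are minimal up to an arbitrary power of the scale $\eps$ of the tower. The parameter $\varphi$ slides the tower along $\gamma$. We then show that sliding accounts for the only small eigenvalue of the Jacobi operator. The corresponding obstruction is removed by choosing a critical point of area on the circle.

\subsubsection{The first stage: approximate solutions}

Let $s$ be arclength on $\gamma$, let $2\theta(s)$ be the angle between the sheets, and define $\kappa_0(s)>0$ by
\[
\kappa_0^2=\int_{\T_{\theta(s)}}\nu_3^2 .
\]
Choose coordinates $(s,x)$, $x\in\R^2$, on a tube about $\gamma=\{x=0\}$ in which the sheets are given by $x\in\R(\cos\theta,\pm\sin\theta)$ and $g=ds^2+\kappa_0^{-2}|dx|^2$ at the points of $\gamma$.

After one circuit of $\gamma$, the coordinate $x$ may return rotated by a multiple of $\pi/2$. A quarter turn, combined with $\tau\mapsto\tau+\pi$, carries $\T_\theta$ to $\T_{\pi/2-\theta}$. So in all cases the surfaces $\T_{\theta(s)}$ form a bundle $\T$ over $\gamma$, with points $(s,y,\tau)$. Let $\hat S$ be $S$ cut along $\tilde\gamma$. Under $x=\eps y$, its four wings correspond to the four ends of the fibers. Fix a cutoff $\chi(x)$, supported in the tube and equal to $1$ near $\gamma$.

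A \emph{configuration} consists of the following data, all smooth in $\eps\in[0,\eps_0]$:
\begin{itemize}
\item a diffeomorphism $\Phi$ of $\R^3$, equal to the identity at $\eps=0$;
\item a positive function $\kappa$ on $\gamma$, equal to $\kappa_0$ at $\eps=0$;
\item a displacement $W=\eta W^\out+\chi W^\inn$, where $W^\out$ is smooth on $\hat S$ and $W^\inn$ is a decaying function on $\T$. At $\eps=0$ we require that $W^\inn=0$ and that $W^\out$ vanish along $\tilde\gamma$.
\end{itemize}

To build surfaces from these data, multiply the graph functions of the ends of $\T$ by $\chi(\eps y)$, so that the ends merge with the wings of $S$. Displace the result by $W$, in the variables $(y,\tau)$, along a fixed transversal field that is the constant normal on each end. Continue this over $\hat S$ as a displacement of size $\eps W^\out$. Finally, take the slice
\[
\tau=\psi(s)/\eps+\varphi,\qquad \psi'=\kappa,
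\]
and put $x=\eps y$. This gives a surface $S_\varphi$, which we regard in the metric $\Phi^*g$. It is $2\pi$-periodic in $\varphi$, independent of $\varphi$ outside the tube, and defined locally in $s$ for every small $\eps$. It closes up when $\eps^{-1}\oint\kappa\,ds=n\pi$, where the integer $n$ has the parity of the number of quarter turns. This happens for a sequence $\eps\to0$.

Below we identify displacements with their normal components. In linearized equations we suppress positive factors that depend only on $s$.

In the local coordinates $(y,\tau)$, the coefficients of $\eps^{-2}\kappa_0^2\Phi^*g$ are smooth functions of $(\eps,s,x)$, Euclidean when $\eps=0$ and $x=0$. Differentiation in $\tau$ along a slice is $\partial_\tau+(\eps/\kappa)\partial_s$. So the mean curvatures of all the slices are given by one function, of the form
\begin{equation}\label{e:H}
\eps H=\eps^2\eta H^\out+H^\inn .
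\end{equation}
Here $\eps H^\out$ is the mean curvature of the graph over $\hat S$ obtained by dropping all decaying terms. It vanishes at $\eps=0$ because $S$ is minimal, so $H^\out$ is smooth on $[0,\eps_0]\times\hat S$. The remainder $H^\inn$ is supported in the tube and decays, by the mean value theorem. Its $\eps$-derivatives also decay, since differentiating a function of $x=\eps y$ produces only polynomial factors in $r$. It vanishes at $\eps=0$ because $\T_\theta$ is minimal.

Let $-\eps Z$ be the normal velocity of $\varphi\mapsto S_\varphi$. The function $Z$ decays, is supported in the tube, and equals $\kappa_0^{-1}\nu_3$ at $\eps=0$. To leading order, the measure $dA\,d\varphi$ equals $\eps\kappa_0^{-1}ds\,dA_{\T_\theta}$. Hence the formula
\[
\int_0^{2\pi}\!\!\int_{S_\varphi}\zeta(s)\,\langle\nabla s,\nu\rangle Z\,dA\,d\varphi=\eps\int\zeta F\,ds\qquad\text{for all test functions }\zeta
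\]
defines a smooth function $F(\eps,s)$, and $F(0,s)=\kappa_0^{-2}\int\nu_3^2=1$. The integral $\int_{S_\varphi}\zeta\,dA$ is periodic in $\varphi$, with derivative $-\eps\int(\langle\nabla\zeta,\nu\rangle-\zeta H)Z\,dA$. Integrating over a period gives the conservation law
\begin{equation}\label{e:noether}
\int_0^{2\pi}\!\!\int_{S_\varphi}\zeta HZ\,dA\,d\varphi=-\eps\int\zeta\,\partial_sF\,ds .
\end{equation}

\begin{claim}\label{c:formal}
For each $k\ge1$ there is a configuration with
\[
H^\out=O(\eps^{k-1}),\qquad H^\inn=O(\eps^k),\qquad F=1+O(\eps^k).
\]
\end{claim}

\begin{proof}
Every configuration has these properties for $k=1$. Assume them for $k$. Let $f$ be the coefficient of $\eps^{k-1}$ in $H^\out$, and let $f_*$ be the coefficient of $\eps^k$ in $H^\inn$. The left side of \eqref{e:noether} is
\[
\eps^k\int\zeta\kappa_0^{-2}\Bigl(\int_{\T_\theta}f_*\nu_3\Bigr)ds+O(\eps^{k+1}),
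\]
and the right side is $O(\eps^{k+1})$. Therefore
\begin{equation}\label{e:obstr}
\int_{\T_{\theta(s)}}f_*\nu_3=0\qquad\text{for every }s.
\end{equation}

Let $V$ be a vector field supported near $\gamma$. Let $u$ be smooth on $\hat S$ and zero along $\tilde\gamma$, with slopes $\alpha_j(s)$ on the four wings. Let $w$ be a function on $\T$ that is a constant plus a decaying function on each end of each fiber. Make the changes
\[
\Phi\mapsto\Phi\circ\exp(\eps^kV),\qquad W\mapsto W+\eps^{k-1}\eta u+\eps^kw .
\]
Here the limiting constants of $w$ are extended smoothly to $\hat S$ and the decaying part is multiplied by $\chi$, so that $W$ keeps its form. On the ends, $\eps^{k-1}u=\eps^k\alpha r+O(\eps^{k+1}r^2)$. On $\hat S$, the term $w$ produces a displacement of order $\eps^{k+1}$. Hence the three estimates persist, and the two coefficients become
\begin{equation}\label{e:lin}
f+L_S(V^\perp+u),\qquad f_*+h+\J(\eta\alpha r+w).
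\end{equation}
Here $h$ is the function in (S2) for the Lie derivative of $g$ along $V$, frozen at $(s,0)$.

By \eqref{e:obstr} and (S3), there are smooth slopes $\alpha^0(s)$ such that $f_*+\J(\eta\alpha^0r)$ is orthogonal to $\nu_1,\nu_2,\nu_3$. Choose $u_0$, smooth on $\hat S$ and supported near $\tilde\gamma$, that vanishes on $\tilde\gamma$ and has these slopes. Compute $L_Su_0$ on $\hat S$, and solve $L_Su_1=-f-L_Su_0$ on the uncut surface $S$ with zero boundary values. The right side is piecewise smooth. By regularity for transmission problems, $u_1$ is $C^1$ on $S$ and smooth on $\hat S$.

Since the sheets are transversal, we can choose $V$ with $V^\perp=u_1$ along $\tilde\gamma$. Put $u=u_0+u_1-V^\perp$. The first expression in \eqref{e:lin} now vanishes. The section $u_1-V^\perp$ is $C^1$ across $\tilde\gamma$, so its slopes satisfy $\alpha_{j+2}=\alpha_j$. By (S2) and (S3), $f_*+h+\J(\eta\alpha r)$ is orthogonal to all the $\nu_i$. Then (S1) supplies a $w$ that makes the second expression vanish.

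At this point $F=1+2\eps^k\mu(s)+O(\eps^{k+1})$ for some function $\mu$. Replace $\kappa$ by $(1+\eps^k\mu)\kappa$, and add $-\eps^k\mu\langle(y,0),\nu\rangle$ to $W$. This displacement has the form allowed for $\eps^kw$. With $s$ frozen, and to order $\eps^k$, the change is a homothety of the tower with ratio $1-\eps^k\mu$. So it leaves both expressions \eqref{e:lin} equal to zero. As $F$ scales like the square of a length, it is multiplied by $1-2\eps^k\mu+O(\eps^{k+1})$. This completes the induction.
\end{proof}

Fix a configuration given by Claim \ref{c:formal} with $k=N$ large, and let $\eps\to0$ through values for which $S_\varphi$ closes up. Call a quantity \emph{negligible} if it is $O(\eps^{N-p})$ with $p$ independent of $N$. Then $H$ is negligible, together with any fixed number of derivatives, including derivatives in $\varphi$. Differentiating $H$ in $\varphi$ shows that $LZ$ is negligible too.

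\subsubsection{The second stage: the Jacobi operator}

\begin{claim}\label{c:gap}
There is $c>0$ such that, for small $\eps$ and all $\varphi$, the Jacobi operator of $S_\varphi$ has exactly one Dirichlet eigenvalue in $(-c,c)$, counted with multiplicity.
\end{claim}

\begin{proof}
Let $\iota$ be the Morse index of $S$, and recall that $n\approx\eps^{-1}$ is the number of half-periods. We show that $-L$ has at most $n+\iota$ eigenvalues below $c$, and at least $n+\iota-1$ below $-c$. Since $LZ$ is negligible and $\int Z^2\approx\eps$, there is also a negligible eigenvalue, and the claim follows. All estimates are uniform in $\varphi$.

\medskip\noindent\emph{Step 1: a coercive estimate.}
Put $R=\eps^{-1/4}$. The levels $\tau\in\pi\Z$ cut the region $r\le R$ into $n$ half-cells. Let $\ell_j(u)$ be the integral of $|A|^2u$ over the $j$-th half-cell, $j\in\Z/n$. Let $P_j$ be the union of the $j$-th and $(j+1)$-st half-cells, so that the cells $P_j$ cover the region twice.

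The complement $S^\out$ of this region is a graph over part of $\hat S$ and converges smoothly to it. After scaling by $\kappa_0/\eps$, the cell $P_j$ is identified with one period of a Scherk tower, truncated at $r=R$. The error is $O(\eps(1+r))$ in the metric and $O(\eps e^{-r/2}+\eps^2)$ in the potential of $L$. Note that $Q$ and $\ell_j$ are scale invariant. On this model period write
\[
u=\langle v_j,\nu\rangle+w_j,\qquad \|w_j\|_*^2=\int\bigl(|\nabla w_j|^2+e^{-r/4}w_j^2\bigr),
\]
where $v_j$ is a horizontal vector and $w_j$ is orthogonal to $\nu_1,\nu_2$ with weight $|A|^2$.

Consider first the untruncated model. The Gauss map turns $Q$ on a half-period into $\int(|\nabla u|^2-2u^2)$ on a hemisphere, whose Neumann eigenvalues are $0,2,2,6,\dots$. So $Q+C(\ell_j^2+\ell_{j+1}^2)$ is nonnegative for large $C$. A null function has the form $\langle v^\pm,\nu\rangle$ on the two halves, and continuity forces $v^+=v^-$. By Rellich's theorem and Hardy's inequality on the ends, the form is at least $c\|w_j\|_*^2$ when evaluated on $w_j$. The same compactness argument gives this for all large finite $R$.

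The functions $\nu_1,\nu_2$ satisfy the Neumann condition on the horizontal boundary curves and are odd under $y\mapsto-y$. Hence the terms involving $v_j$ reduce to exponentially small boundary integrals at $r=R$. Taking the errors of the identification into account, and using $\eps R\to0$, we get
\begin{equation}\label{e:cell}
Q_{P_j}(u)+C\int_{P_j}u^2\,dA+C\bigl(\ell_j(u)^2+\ell_{j+1}(u)^2\bigr)\ge c\|w_j\|_*^2-C\eps|v_j|^2 ,
\end{equation}
where $dA$ is the unscaled area.

On each wing, the restriction of $w_j$ to $r=R$ has squared $L^2$ norm at most $CR\|w_j\|_*^2$. The normals of the wings span the horizontal plane. Therefore
\begin{equation}\label{e:trace}
\eps\sum_j|v_j|^2\le C\int_{\{r=R\}}u^2+C\eps R\sum_j\|w_j\|_*^2 .
\end{equation}
By the trace inequality, the first term is at most $\delta\int_{S^\out}|\nabla u|^2+C_\delta\int_{S^\out}u^2$ for any $\delta>0$. Summing \eqref{e:cell} gives
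\begin{equation}\label{e:coer}
\begin{split}
Q(u)+C\int u^2+C\sum_j\ell_j(u)^2&\ge c\,E(u)^2,\\
\text{where}\quad E(u)^2&=\|u\|^2_{H^1(S^\out)}+\sum_j\bigl(\|w_j\|_*^2+\eps|v_j|^2\bigr).
\end{split}
\end{equation}

\medskip\noindent\emph{Step 2: passing to the limit.}
Let $u_\eps$ vanish on the boundary and have $E(u_\eps)$ bounded. Its squared $L^2$ norm on the union of the cells is $O(\eps R)$. So a subsequence converges to some $u_0\in H^1(\hat S)$, weakly in $H^1$ on the wings and strongly in $L^2$. On opposite wings, the traces at $r=R$ are the normal components of the same vectors $v_j$, up to an error whose squared $L^2$ norm is $O(\eps R)$. Hence $u_0$ has no jump across $\tilde\gamma$, and $u_0\in H^1_0(S)$.

Let $U$ be a smooth section on $S$ that vanishes on $\partial S$. Near $\gamma$ choose a vector field $V$, orthogonal to $\gamma$ along $\gamma$, with $V^\perp=U$ on both sheets. Define $U_\eps$ on $S_\varphi$ to be $\langle V,\nu\rangle$ near $\gamma$ and the transplant of $U$ elsewhere, joined by a fixed cutoff. On $P_j$ it differs from $\langle V(s_j,0),\nu\rangle$ by $O(\eps(1+r))$, where $s_j$ is the position of the cell, and the scaled gradient of the difference is $O(\eps)$. Thus $E(U_\eps)$ is bounded and $\ell_j(U_\eps)=O(\eps)$. We claim that
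\begin{equation}\label{e:conv}
Q(u_\eps,U_\eps)\longrightarrow Q_S(u_0,U).
\end{equation}

Write the left side as $-\int u_\eps LU_\eps$. On $S^\out$, $LU_\eps\to L_SU$ uniformly. Up to a negligible term, $L\langle V,\nu\rangle$ is the variation of $H$ when the metric varies by its Lie derivative along $V$. On $P_j$ it therefore equals $\eps^{-1}h_j+O(1)$, with $h_j$ as in (S2). The bounded term contributes $o(1)$. Since $h_j$ is orthogonal to $\nu_1,\nu_2$ over a full period, the other term contributes at most
\[
C\eps\sum_j\bigl(\|w_j\|_*+\eps|v_j|\bigr)\le C\eps^{1/2}E(u_\eps).
\]
This proves \eqref{e:conv}. In particular $Q(U_\eps)\to Q_S(U)$.

\medskip\noindent\emph{Step 3: the upper count.}
Let $\mathcal N$ be the span of the $\iota$ negative eigenfunctions of $S$, and choose $U\mapsto U_\eps$ linearly on $\mathcal N$. Impose the $n+\iota$ conditions that all $\ell_j(u)$ vanish and that $u$ is orthogonal to $U_\eps$ for all $U\in\mathcal N$. We claim that then $Q(u)\ge c\int u^2$.

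Otherwise there are such $u_\eps$ with $\int u_\eps^2=1$ and $\limsup Q(u_\eps)\le0$. By \eqref{e:coer} and Step 2, they subconverge to some $u_0$ of norm one that is orthogonal to $\mathcal N$. For a smooth $U$, the left side of \eqref{e:coer} is nonnegative on $u_\eps-U_\eps$. Using \eqref{e:conv} and $\sum_j\ell_j(U_\eps)^2=O(\eps)$, we obtain
\[
\liminf Q(u_\eps)\ge 2Q_S(u_0,U)-Q_S(U)-C\int(u_0-U)^2 .
\]
Letting $U\to u_0$ in $H^1_0(S)$ gives $Q_S(u_0)\le0$. This contradicts the nondegeneracy of $S$.

\medskip\noindent\emph{Step 4: the lower count.}
Let $b\in\R^{\Z/n}$ satisfy $\sum b_j=0$, and put $d_j=b_j-b_{j-1}$. Then $|b|\le n|d|$. Let $\beta(\tau)$ equal $b_j$ on the $j$-th half-period, except that it interpolates linearly where $|\tau-j\pi|<\delta$. Thus $\nabla\beta=\sum d_j\nabla\beta_j$, where $\beta_j$ is a unit step at $\tau=j\pi$.

Choose bump functions $\xi_j$ with uniformly bounded scaled $C^1$ norms, supported in $|\tau-j\pi|<1$ and $r\le C$, even under $y\mapsto-y$, and such that $\int_{\{\tau=j\pi\}}\xi_j\langle\nabla\tau,\nabla\nu_3\rangle=\kappa_0$ on the model. Put
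\[
u_b=\beta Z+t\sum_jd_j\xi_j .
\]
Integration by parts gives, for every $u$,
\begin{equation}\label{e:parts}
Q(\beta Z,u)=\int\langle\nabla\beta,Z\nabla u-u\nabla Z\rangle-\int\beta u\,LZ .
\end{equation}
Up to a negligible multiple of $|b|^2$, it follows that
\[
Q(u_b)=\sum_jd_j^2\Bigl(\int Z^2|\nabla\beta_j|^2+2t\int\langle\nabla\beta_j,Z\nabla\xi_j-\xi_j\nabla Z\rangle+t^2Q(\xi_j)\Bigr).
\]
Let $\eps\to0$. The first integral becomes $O(\delta)$, because $\nu_3$ vanishes at $\tau=j\pi$. The second becomes $-1+o(1)$ as $\delta\to0$. Fixing first $t$ and then $\delta$ small, we get $Q(u_b)\le-c|d|^2$ for small $\eps$. Also $\int u_b^2\le C\eps^2|b|^2\le C|d|^2$.

For $U\in\mathcal N$, \eqref{e:parts} writes $Q(u_b,U_\eps)$, up to a negligible error, as a sum of the $d_j$ times integrals near $\tau=j\pi$. On the model these integrals vanish, because $\langle V(s_j,0),\nu\rangle$ is odd under $y\mapsto-y$ while $\nu_3$, $\beta_j$ and $\xi_j$ are even. So each is $O(\eps\|U\|)$, and $|Q(u_b,U_\eps)|\le C\eps^{1/2}|d|\,\|U\|$. Together with \eqref{e:conv}, this gives
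\[
Q(u_b+U_\eps)\le-c\bigl(|d|^2+\|U\|^2\bigr)\le-c'\int(u_b+U_\eps)^2 .
\]
These sections form a space of dimension $n-1+\iota$, and the claim is proved.
\end{proof}

\subsubsection{Defining the surfaces $S_k$}

By Claim \ref{c:gap}, $Z/\|Z\|_{L^2}$ is negligibly close to the eigenfunction of the small eigenvalue. So the problem
\[
Lu-\lambda Z=f,\qquad \int uZ=0,\qquad u|_{\partial S_\varphi}=0
\]
has a unique solution $(u,\lambda)$, with $\|u\|_{L^2}\le C\|f\|_{L^2}$. After scaling by $\eps^{-1}$, the surfaces have uniformly bounded local geometry and area $O(\eps^{-2})$. By Schauder estimates, the solution operator from $C^{0,\alpha}$ to $C^{2,\alpha}\times\R$ has norm $O(\eps^{-p})$, with $p$ independent of $N$. The nonlinear terms of the mean curvature of a normal graph, and the $\varphi$-derivatives of all the data, are also bounded by fixed powers of $\eps^{-1}$.

For large $N$, the contraction principle therefore gives a unique small $u_\varphi\perp Z$, zero on the boundary, whose graph has mean curvature $\lambda(\varphi)Z$. Both $u_\varphi$ and $\partial_\varphi u_\varphi$ are negligible. By uniqueness the graphs are periodic in $\varphi$, and their boundary does not move. Their area has derivative
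\[
\eps\lambda(\varphi)\,(1+o(1))\int Z^2 .
\]
At a value of $\varphi$ that maximizes area we have $\lambda=0$, so the graph is minimal. Its image under $\Phi$ is the required surface.

Properties (a.1) and (a.3) hold by construction. For (a.2), note that $W$ is bounded and tends to zero for $r\le\eps^{-1/2}$, while the ends of $\T_\theta$ separate linearly in $r$. So the displaced bundle and its slices are embedded in the tube, and a negligible $C^2$ perturbation preserves this. \qed

\subsection{Proof of Lemma \ref{l:insert}}

This is a connected sum construction of a familiar type (compare \cite{Ya}). It has no obstruction because the boundary is free to move.

Near $q_i$, the surface $S$ is the graph over $\Pi_i$ of a function $h_i=O(r^2)$, where $r=|x|$. The $i$-th end of $M$ is the graph of a function $m_i=a_i\log r+b_i+O(1/r)$. Join $\eps M$ to $S$ by the graphs of $h_i(x)+\eps m_i(x/\eps)$. Cut off the first term at a fixed large multiple of $\eps$, and the second at a fixed small radius. This gives a surface $\tilde S_\eps$ that coincides with $\eps M$ near the marked points.

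Let $\varrho$ be a weight comparable to $\eps$ on the core, to $r$ on the annuli, and to $1$ elsewhere. The minimal surface operator is the Laplacian plus terms that are at least cubic. Estimating the mixed terms and the cutoff errors gives
\[
|H|\le C\bigl(\eps^2\varrho^{-2}+\eps|\log\eps|\bigr)\le C\eps^{1/2}\varrho^{-1/2},
\]
with the corresponding bounds for derivatives. We use scale-invariant H\"older norms, with weight $\varrho^{3/2}$ for $u\in C^{2,\alpha}$ and weight $\varrho^{-1/2}$ for $Lu\in C^{0,\alpha}$.

The operator $L$ has a bounded right inverse in these norms on each of the two limit surfaces.
\begin{itemize}
\item On $S$, a function $f=O(r^{-1/2})$ lies in $L^3$. Solving on a slightly larger nondegenerate surface gives a solution that is affine plus $O(r^{3/2})$ at each $q_i$. We remove the affine parts by Claim \ref{c:flex}(ii).
\item On $M$, the operator is Fredholm because $3/2$ is not an integer, and its cokernel consists of the Jacobi fields that are $O(r^{-3/2})$ \cite{LM}. By Claim \ref{c:kusner} it is onto. The Jacobi fields of rigid motions grow at most linearly and take every $1$-jet at a given point. Subtracting them, we make the $1$-jets of the solution vanish at the marked points.
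\end{itemize}

Given $f$ on $\tilde S_\eps$, split it by a cutoff at $r\approx\eps^{1/2}$. Solve for the inner part on $\eps M$ and for the outer part on $S$. Cut off the first solution between $r=2\eps^{1/2}$ and $r=\eps^{1/4}$, and the second between $r=\eps^{1/2}$ and $r=\eps^{3/4}$. Use cutoffs that are functions of $\log r$, with scale-invariant derivatives $O(1/|\log\eps|)$. On the respective supports, $\tilde S_\eps$ is $o(1)$-close to $\eps M$ and to $S$ in the scale-invariant sense. So the sum solves $Lu=f$ up to an error $o(1)\|f\|$. A Neumann series gives a uniformly bounded right inverse on $\tilde S_\eps$, whose values have zero $1$-jets at the marked points.

The nonlinear terms are $O(\|u\|^2)$ in these norms. The contraction principle gives a minimal graph with $|u|+\varrho|\nabla u|\le C\eps^{1/2}\varrho^{3/2}$. Properties (b.1)--(b.3) follow. \qed

\subsection{Proof of Lemma \ref{l:embed}}

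Call a minimal surface $S$ \emph{layered} if there are compact subsets $S^0\subset\dots\subset S^m=S$ such that:
\begin{enumerate}[(L1)]
\item $S^0$ has no triple points;
\item $X$ is injective on the closure of $S^i\setminus S^{i-1}$, for $i\ge1$;
\item no point of the frontier of $S^i$ in $S$ has the same image as another point of $S^i$.
\end{enumerate}
Each condition is stable under small $C^1$ perturbations.

\subsubsection{Removing double curves}

\begin{claim}\label{c:layer}
A layered surface over $C$ can be turned into an embedded minimal surface over $C$ by finitely many operations of the following kinds: arbitrarily small perturbations, changes outside a neighborhood of $C$, and applications of Lemma \ref{l:double} at arbitrarily small scales.
\end{claim}

\begin{proof}
Put $S$ in general position. Choose a smooth convex body $C'$, with $C\subset\Int C'$, such that $S$ lies over $C'$ and $\partial C'$ is transversal to $S$ and to the double curves. Discard the part of $S$ outside $C'$. By (L1) and (L3), the double points of $S^0$ form disjoint simple closed curves and simple arcs ending on $\partial C'$. Their preimages in $S^0$ avoid its frontier.

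We close up the arcs. Join the two ends of each by a new arc outside $C'$, with the new arcs pairwise disjoint. Prolong the two sheets along each new arc as narrow bands that cross transversally. Near $\partial C'$ the bands are taken to be the minimal extension of $S$.

The bands become minimal after a change of metric outside $C'$. Take coordinates $(s,x_1,x_2)$ along the new arc in which they are $\{x_1=0\}$ and $\{x_2=0\}$, and add to the metric the tensor
\[
x_1f_1(s,x_2)\,dx_2^2+x_2f_2(s,x_1)\,dx_1^2 .
\]
The first variation of the area of $\{x_1=0\}$ does not involve the coefficient of $dx_1^2$, and it changes by a nonzero multiple of $f_1$. The symmetric statement holds for the other band. So $f_1$ and $f_2$ can be chosen to make both bands minimal, and they vanish near $\partial C'$. After narrowing the bands and cutting off the tensor, we have a Riemannian metric that is Euclidean near $C'$.

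Now apply Lemma \ref{l:double} to the closed double curves of $S^0$, one at a time. Before each application, move the boundary slightly to make the surface nondegenerate. The remaining curves persist by transversality. Afterwards discard everything outside a small neighborhood of $C$. The result is minimal in the Euclidean metric, and its part $S^0$ is embedded.

The surgeries take place in the interior of $S^0$, so (L2) persists. By (L3), the images of the frontiers of the $S^i$ avoid the curves, so (L3) persists too. Now $S^1$ is the union of two injectively immersed sets, and hence it has no triple points. Thus $S^1\subset\dots\subset S^m$ is a shorter layering, and we conclude by induction on $m$.
\end{proof}

\subsubsection{Removing triple points}

By Claim \ref{c:layer}, it suffices to make $S$ layered while keeping all double points in $\Lambda$ and changing $S$ arbitrarily little outside $\Lambda$. Put $S$ in general position and start with $m=0$, so that (L2) and (L3) are vacuous. We keep these two conditions and lower the number of triple points of $S^0$ one at a time.

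After a further small perturbation to general position, let $q\in\Lambda$ be a triple point of $S^0$. No fourth sheet of $S$ passes through $q$. The tangent planes $(\Pi_1,\Pi_2,\Pi_3)$ at $q$ form a \emph{transversal triple}, meaning that their normals are independent. We first describe a move that tilts one of these planes.

Let $\Pi'$ make a small angle $\delta>0$ with $\Pi_1$, and let $l$ be the line in $\Pi_1$ orthogonal to $\Pi_1\cap\Pi'$. Call the tilt from $\Pi_1$ to $\Pi'$ \emph{admissible} if $l$ makes an angle of at least $\pi/10$ with both $\Pi_1\cap\Pi_2$ and $\Pi_1\cap\Pi_3$.

Take the catenoid centered at the origin, with waist radius one and ends parallel to $\Pi_1$, and call one of its halves \emph{upper}. The upper half contains a point $p$ whose tangent plane is parallel to $\Pi'$. This point is at distance of order $1/\delta$ from the axis, in the direction of $l$, and at height $O(|\log\delta|)$. For an admissible tilt with $\delta$ small, it follows that:
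\begin{itemize}
\item the planes $p+\Pi_2$ and $p+\Pi_3$ miss the waist circle;
\item their common line meets the upper half only at $p$, and does so transversally.
\end{itemize}
The bound required on $\delta$ is uniform on compact sets of transversal triples.

Next choose an embedded minimal surface $Y\subset\Lambda$ over $C$ that passes through $q$ with tangent plane $\Pi_1$. If $\Pi_1$ is horizontal, take a large horizontal disk. Otherwise take a piece of a catenoid with vertical axis. Such a catenoid has tangent planes of every nonhorizontal direction, and the piece fits in $\Lambda$ when its waist is small enough.

Apply Lemma \ref{l:insert} at $q$ to the disjoint union of $S$ and $Y$. The model $M$ consists of the unit catenoid above and the planes $p+\Pi_2$ and $p+\Pi_3$, with $p$ marked on all three. Attach the upper end to the first sheet, the lower end to $Y$, and the planes to the other two sheets. Add the upper half of the neck and the two planar pieces to every $S^i$, and let $S^{m+1}$ be the whole new surface.

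The last layer consists of the lower half of the neck together with $Y$ minus a disk. It is embedded by (b.1)--(b.3), so (L2) holds. The only new frontier is the waist. By (b.2), no other point of $S^m$ is mapped to it, so (L3) holds. All double points still lie in $\Lambda$.

Three graphs as in (b.3) over transversal planes have no common point if the constant in (b.3) is small. Together with (b.2), this shows that the new $S^0$ has exactly one triple point near $q$. Its tangent planes are exactly $(\Pi',\Pi_2,\Pi_3)$, and no other sheet passes through it. The other triple points of $S^0$ are only perturbed. This completes the move, and it can be repeated at a smaller scale.

The space of transversal triples is the quotient of $GL(3,\R)$ by the diagonal matrices, so it is connected. Join $(\Pi_1,\Pi_2,\Pi_3)$ by a path to the triple given by the ends of Kusner's surface. Follow the path by small changes of one plane at a time. Each small change is a composition of two admissible tilts of comparable size. To see this, apply the inverse function theorem to tilts in two independent directions, chosen at angles greater than $\pi/9$ from the two excluded lines. So finitely many moves reach Kusner's triple exactly.

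Finally apply Lemma \ref{l:insert} with $M$ equal to Kusner's surface, and add the inserted piece to every $S^i$. By Claim \ref{c:kusner}, (b.2) and (b.3), the triple point disappears and no new one is created in $S^0$. Conditions (L2) and (L3) are unaffected. Repeating this for each triple point of $S^0$ gives (L1). \qed

\subsection{Proof of Lemma \ref{l:stop}}

Let $\Lambda=\{a<x_3<b\}$. By Lemma \ref{l:embed}, it suffices to find immersed minimal surfaces over $C$ that lie in $\{x_3<b\}$, have all their double points in $\Lambda$, and converge to $\Sigma$ in $\Int C\cap\{x_3<a\}$.

\paragraph{Closing the cut.}
Choose $c\in(a,b)$ and a smooth convex body $C'$, with $C\subset\Int C'$, such that $\Sigma$ lies over $C'\cap\{x_3\le c\}$. Make the choice generic, so that $M=\Sigma\cap C'\cap\{x_3\le c\}$ is a surface with corners. It is orientable, since it is properly embedded in a convex set.

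The boundary of $M$ meets the plane $\{x_3=c\}$ in closed curves and arcs. Round off the corners. Join the endpoints of each arc by a new abstract arc, mapped into $\Lambda\setminus C$. Continue the oriented tangent planes along the new arcs, and apply the Mergelyan theorem. We obtain a conformal minimal immersion $X$ of a thin oriented neighborhood $M'$ of the union. It is nonflat on each component and as close as we like to the inclusion on $M$. Its image lies in $\{x_3<b\}$ and its double points lie in $\Lambda$.

Each old arc, together with its new arc, is parallel to a boundary component of $M'$. Let $\Gamma$ be the union of these components and of those parallel to the closed curves in $\{x_3=c\}$. Then $X(\Gamma)\subset\Lambda$, and the rest of $\partial M'$ is mapped outside $C$.

\paragraph{Pushing $\Gamma$ outside $C$.}
We use an explicit case of the Riemann--Hilbert deformation of Alarc\'on and Forstneri\v c \cite{AF}. Write
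\[
X=\re\int\bigl(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\bigr),
\]
where $s_1,s_2$ are holomorphic sections, without common zeros, of a square root of the canonical bundle. After moving $\Gamma$ slightly, choose a thin collar $U$ of $\Gamma$ with $X(U)\subset\Lambda$ and $s_2\ne0$ on $U$. Each component of $U$ has a holomorphic coordinate $z$ with $r_0\le|z|\le1$ and $\Gamma=\{|z|=1\}$. It also has a section $\sigma$ with $\sigma^2=z^e\,dz$, where $e\in\{0,1\}$.

Fix $r_1\in(r_0,1)$ and a cutoff $\chi$ that vanishes near $|z|=r_0$ and equals $1$ for $|z|\ge r_1$. Solving a $\bar\partial$-equation on a neighborhood of $M'$, we get holomorphic sections
\[
t_k=\lambda\sqrt{2k+e+1}\,\chi z^k\sigma+O(k\,r_1^k),
\]
where $\lambda>0$ is a constant to be chosen. Replace $s_1$ by $s_1+t_k$. On a homology basis contained in $M'\setminus U$, the periods change by exponentially small amounts.

These changes can be corrected, because the period map is a submersion at $(s_1,s_2)$. Indeed, $X$ is nonflat, so the tangent spaces of the null quadric at the values of $\partial X$ along any arc span $\mathbb C^3$. Hence continuous variations of $(s_1,s_2)$, supported on an arc belonging to just one basis curve, change the period of that curve arbitrarily. If the union of the basis curves is chosen to be Runge, Mergelyan's theorem for functions replaces these variations by holomorphic ones. So an exponentially small holomorphic correction restores the periods.

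The corrected sections have no common zeros for large $k$: the second has no zeros on $U$, and both change little outside $U$. They define conformal minimal immersions $X_k$ that converge to $X$ on $M'\setminus U$. The radial integrals of $|t_ks_j|$ in $U$ are $O(k^{-1/2})$. Therefore, uniformly on $U$,
\[
X_k=X+\lambda^2\re\bigl(z^{2k+e+1}(1,i,0)\bigr)+o(1).
\]
The added term is horizontal and has length $\lambda^2$ on $\Gamma$. Fix $\lambda$ large and then let $k\to\infty$. We get $X_k(\Gamma)\cap C=\emptyset$ and $X_k(U)\subset\Lambda$, so these immersions have the required properties. \qed

\section{Proof of the main Theorems}\label{s:main}

The recursive step is the following lemma.

\begin{lemma}\label{l:step}
Let $K\subset\Int K'$ be convex bodies, and let $\Sigma$ be an embedded minimal surface over $K$. There are a compact set $T\subset\Int K'\setminus K$, a convex polyhedron $P$ with $K\subset\Int P$ and $P\subset\Int K'$, and embedded minimal surfaces $\Sigma'$ over $K'$, arbitrarily close to $\Sigma$ in a fixed neighborhood of $K$, such that:
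\begin{enumerate}[\rm({c}.1)]
\item $\Sigma'\cap T=\emptyset$, and every path from $K$ to $\partial K'$ that misses $T$ has length greater than $1$;
\item $\Sigma'\cap\partial P$ lies in a single component of $\Sigma'\cap(\Int K'\setminus K)$;
\item $\Sigma'\cap(\Int K'\setminus K)$ contains a compact subsurface of positive genus.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ be a closed ball that contains $K'$ in its interior.

\emph{Extension.} Choose closed halfspaces $H_1,\dots,H_k$ that contain $K$ in their interiors and such that $\Sigma$ lies over $B\cap H_1\cap\dots\cap H_k$. For $j=1,\dots,k$, apply Lemma \ref{l:stop} with $C=B\cap H_{j+1}\cap\dots\cap H_k$, using a slab that lies just inside $H_j$ and misses $K$. This gives an embedded surface over $B$ that is close to $\Sigma$ near $K$.

\emph{Connection.} Choose a convex polyhedron $P$ and a convex body $K''$ with
\[
K\subset\Int P,\qquad P\subset\Int K'',\qquad K''\subset\Int K',
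\]
such that the planes of the faces of $P$ are transversal to the surface. Put $O=\Int K''\setminus K$. Add a large disk in each of these planes. The disks miss $K$, and the abstract disjoint union is layered, with one disk in each new layer. It has the following property.

\begin{quote}
Any two points mapped to $\partial P$ can be joined by a path in $X^{-1}(O)$, if finitely many jumps between sheets are allowed at transversal intersections.
\end{quote}

By compactness and transversality, small perturbations preserve this property. By (a.3), so does Lemma \ref{l:double}: a path that crosses $\gamma$, or jumps there, can be rerouted through the tower. Apply Claim \ref{c:layer}. The resulting surface is embedded, so no jumps remain, and (c.2) holds within $O$.

The edges of $P$ were transversal double points in $O$. Hence some application of Lemma \ref{l:double} involved a curve that meets $O$. The last such application leaves many periods of a Scherk tower in $O$, which gives (c.3).

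\emph{The labyrinth.} Apply Claim \ref{c:lab} to $K''$ and $K'$, and let $T=\bigcup T_j$. For $j=1,\dots,l$, apply Lemma \ref{l:stop} with $C=B$, using a slab that strictly separates $T_j$ from the convex hull of $K''\cup T_1\cup\dots\cup T_{j-1}$. The new surface misses $T_j$ and is as close as we like to the previous one near that convex hull. So it still misses the earlier obstacles, and it still satisfies (c.2) and (c.3). After $l$ steps we have (c.1).
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Theorem A is the case of Theorem B in which $K$ is a point and $\Sigma$ is a flat disk centered there. To prove Theorem B, exhaust $D$ by convex bodies $K_n\subset\Int K_{n+1}$ such that $K\subset\Int K_0$ and $\Sigma_0=\Sigma$ lies over $K_0$. Obtain $\Sigma_{n+1}$ from $\Sigma_n$ by applying Lemma \ref{l:step} to $K_n$ and $K_{n+1}$, and let $P_n$ be the corresponding polyhedron.

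Embeddedness and properties (c.1)--(c.3) are stable under small perturbations near $K_{n+1}$. If the approximations are chosen close enough, the $\Sigma_n$ therefore converge in $D$, smoothly and with multiplicity one. The limit $\Sigma_\infty$ is a properly embedded minimal surface in $D$. It satisfies (c.1)--(c.3) for every $n$, and it is as close as we wish to $\Sigma$ in $\Int K_0$.

A divergent path in $\Sigma_\infty$ leaves every $K_n$. By (c.1) it spends length at least $1$ in each of infinitely many disjoint shells. So $\Sigma_\infty$ is complete. By (c.3) it has infinite genus.

A component of $\Sigma_\infty\setminus K_n$ that is not relatively compact in $\Sigma_\infty$ meets $\partial P_m$ for all large $m$. By (c.2) there is only one such component. Since a minimal surface without boundary has no compact components, $\Sigma_\infty$ is connected and has one end.
\end{proof}

Taking $D$ to be a ball answers the embedded form of Calabi's question.

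\begin{corollary}
There is a complete, connected, embedded minimal surface contained in the unit ball of $\R^3$. In particular, complete embedded minimal surfaces need not be proper in $\R^3$.
\end{corollary}

Following Meeks and P\'erez \cite{MP}, an open region is \emph{universal} if every complete, connected, properly immersed minimal surface in it is recurrent, or is parabolic with boundary. Mart\'in and Morales \cite{MM} showed that convex domains are not universal. If $D\ne\R^3$ is convex, some nonconstant affine function is positive on $D$. It restricts to a nonconstant positive harmonic function on the surface of Theorem A, which gives the following strengthening.

\begin{corollary}
A convex domain $D\ne\R^3$ fails to be universal even if only embedded minimal surfaces are considered.
\end{corollary}

\begin{thebibliography}{99}\small
\bibitem{ADFL} A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c and F. J. L\'opez, \emph{Minimal surfaces in minimally convex domains}, Trans. Amer. Math. Soc. 371 (2019).
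\bibitem{AF} A. Alarc\'on and F. Forstneri\v c, \emph{The Calabi--Yau problem, null curves, and Bryant surfaces}, Math. Ann. 363 (2015).
\bibitem{AFL} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez, \emph{Minimal Surfaces from a Complex Analytic Viewpoint}, Springer, 2021.
\bibitem{AGL} A. Alarc\'on, J. Globevnik and F. J. L\'opez, \emph{A construction of complete complex hypersurfaces in the ball with control on the topology}, J. Reine Angew. Math. 751 (2019).
\bibitem{AL1} A. Alarc\'on and F. J. L\'opez, \emph{Minimal surfaces in $\R^3$ properly projecting into $\R^2$}, J. Differential Geom. 90 (2012).
\bibitem{AL2} A. Alarc\'on and F. J. L\'opez, \emph{Complete bounded embedded complex curves in $\mathbb C^2$}, J. Eur. Math. Soc. 18 (2016).
\bibitem{AM} S. Aryan and A. D. McWeeney, \emph{On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions}, arXiv:2602.16048.
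\bibitem{Br} R. Bryant, \emph{Surfaces in conformal geometry}, Proc. Sympos. Pure Math. 48 (1988).
\bibitem{CM} T. H. Colding and W. P. Minicozzi II, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. 167 (2008).
\bibitem{FMM} L. Ferrer, F. Mart\'in and W. H. Meeks III, \emph{Existence of proper minimal surfaces of arbitrary topological type}, Adv. Math. 231 (2012); arXiv:0903.4194.
\bibitem{Gl} J. Globevnik, \emph{A complete complex hypersurface in the ball of $\mathbb C^N$}, Ann. of Math. 182 (2015).
\bibitem{JX} L. P. Jorge and F. Xavier, \emph{A complete minimal surface in $\R^3$ between two parallel planes}, Ann. of Math. 112 (1980).
\bibitem{Ka1} N. Kapouleas, \emph{Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. 47 (1997).
\bibitem{Ka2} N. Kapouleas, \emph{Doubling and desingularization constructions for minimal surfaces}, arXiv:1012.5788.
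\bibitem{Ku} R. Kusner, \emph{Conformal geometry and complete minimal surfaces}, Bull. Amer. Math. Soc. 17 (1987).
\bibitem{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem{MM} F. Mart\'in and S. Morales, \emph{Complete proper minimal surfaces in convex bodies of $\R^3$}, Duke Math. J. 128 (2005).
\bibitem{MP} W. H. Meeks III and J. P\'erez, \emph{Conformal properties in classical minimal surface theory}, Surveys in Differential Geometry IX (2004).
\bibitem{MPR} W. H. Meeks III, J. P\'erez and A. Ros, \emph{The embedded Calabi--Yau conjecture for finite genus}, Duke Math. J. 170 (2021).
\bibitem{MR} W. H. Meeks III and H. Rosenberg, \emph{The minimal lamination closure theorem}, Duke Math. J. 133 (2006).
\bibitem{MoR} S. Montiel and A. Ros, \emph{Schr\"odinger operators associated to a holomorphic map}, Lecture Notes in Math. 1481, Springer, 1991.
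\bibitem{Na} N. Nadirashvili, \emph{Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces}, Invent. Math. 126 (1996).
\bibitem{Tr} M. Traizet, \emph{Construction de surfaces minimales en recollant des surfaces de Scherk}, Ann. Inst. Fourier 46 (1996).
\bibitem{Wh} G. B. Whitham, \emph{Linear and Nonlinear Waves}, Wiley, 1974.
\bibitem{Ya} S.-D. Yang, \emph{A connected sum construction for complete minimal surfaces of finite total curvature}, Comm. Anal. Geom. 9 (2001).
\end{thebibliography}
\end{document}
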